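\documentclass[11pt,oneside]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsfonts,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathcal{D}}
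\newcommand{\ch}{\mathsf{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}

\title[Optimal spectral gap for zeros of random sections]
{Optimal spectral gap and intrinsic geometry of the zeros of random
holomorphic sections and CR functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a polarized K\"ahler manifold of dimension $n$, and let $Z_k$ be the
zero set of a Gaussian holomorphic section of $E\otimes L^k$, of dimension
$m\geq1$, with the induced metric. We prove that, with overwhelming probability,
the $j$-th Laplace eigenvalue of $Z_k$ equals $m/n$ times the $j$-th eigenvalue
of $M$, up to $O(k^{-1+\eps})$. In particular, random complete intersections in
projective space asymptotically attain the upper bound of Bourguignon, Li and
Yau: their spectral gap is optimal. We also show that the Cheeger constant of
$Z_k$ is bounded below and that its diameter is bounded above, with explicit
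constants. As applications we determine the low spectrum of the hyperbolic
metric on a random algebraic curve, and that of the sub-Laplacian on the zero
set of random CR functions on a circle bundle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

Using their semi-classical calculus of Toeplitz operators \cite{HHMS23},
Herrmann, Hsiao, Marinescu and Shen \cite{HHMS24} proved that the zero sets of
random CR functions become equidistributed as the frequency grows. In this paper
we study the geometry of random zero sets \emph{from the inside}: their
spectrum, their isoperimetric constant and their distance function. We work in
the basic case of the theory, that of CR functions of frequency $k$ on the circle
bundle of a positive line bundle $L$, or equivalently of holomorphic sections
of $L^k$.

Tian's theorem \cite{Ti90} on induced Fubini--Study metrics led Shiffman and
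Zelditch \cite{SZ99} to the equidistribution of random divisors. Much more is
now known about the currents of integration, also in higher codimension. See
\cite{DS06} for the speed of convergence, \cite{BCLM26} for vector bundles and
\cite{Guo26} for central limit theorems. Such results do not tell how the many
sheets of a zero set are joined to each other. A smooth plane curve close to a
reducible one has an arbitrarily small first eigenvalue, however well it is
distributed. Moreover, the diameters of smooth plane curves are unbounded, by a
theorem of Bogomolov \cite{Bog94}.

Random regular graphs have an asymptotically optimal spectral gap, by
Friedman's theorem \cite{Fr08}. So do Weil--Petersson random hyperbolic
surfaces, by the work of Anantharaman and Monk \cite{AM25}. The spectral gap of
random algebraic varieties was studied by Ancona and Gayet. They obtained lower
bounds of the form $\exp(-k^C)$ in general \cite{AG23}. For curves they bounded
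the gap and the Cheeger constant below by negative powers of $k$ \cite{AG24}.
These are the best earlier bounds known to us. We show that the gap does not tend
to zero, that every eigenvalue has an explicit limit, and that in projective
space the limiting gap is the largest possible.

Let $M$ be a compact connected complex manifold of dimension $n\geq2$, and let
$(L,h^L)$ be a positive holomorphic line bundle with curvature $R^L$. We equip
$M$ with the K\"ahler form $\omega=\frac i2R^L$ and the associated Riemannian
metric $g$. Let $(E,h^E)$ be a holomorphic Hermitian vector bundle of rank $r$,
where $1\leq r\leq n-1$, and put
\[
m:=n-r,\qquad E_k:=E\otimes L^k .
\]
Let $s_k=\sum_ia_iS_i$, where $\{S_i\}$ is an $L^2$-orthonormal basis of
$H^0(M,E_k)$ and the $a_i$ are independent standard complex Gaussian variables.
For large $k$, the zero set $Z_k:=\{s_k=0\}$ is almost surely a complex
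submanifold of dimension $m$. We give it the metric induced by $g$.

For a compact Riemannian manifold $N$ we write
$0=\lambda_0(N)\leq\lambda_1(N)\leq\ldots$ for the eigenvalues of the Laplacian
$\Delta=d^*d$, repeated according to multiplicity. An event depending on $k$
holds \emph{with overwhelming probability} (w.o.p.) if its complement has
probability $O(k^{-A})$ for every $A>0$. By the Borel--Cantelli lemma, it then
holds almost surely for all large $k$.

\begin{theorem}\label{thm:spectrum}
For every $j\in\N_0$ and $\eps>0$ we have, with overwhelming probability,
\begin{equation}\label{eq:main}
\Big|\lambda_j(Z_k)-\frac mn\,\lambda_j(M)\Big|\leq k^{-1+\eps}.
\end{equation}
Furthermore, w.o.p., for every eigenfunction $u$ on $Z_k$ with eigenvalue
$\lambda_j(Z_k)$ there is an eigenfunction $\phi$ on $M$ with eigenvalue
$\lambda_j(M)$ such that
\[
\|u-\phi\|_{H^1(Z_k)}\leq k^{-1/2+\eps}\|u\|_{L^2(Z_k)} .
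\]
The same statements hold for the Bochner Laplacians $\nabla^*\nabla$ of $F$ and
$F|_{Z_k}$, where $F\to M$ is any fixed Hermitian vector bundle with a unitary
connection.
\end{theorem}

Take $M=\CP^n$ and $L=\mathcal O(1)$ with the standard metric. Then $g$ has
holomorphic sectional curvature $4$, and $\lambda_1(M)=4(n+1)$. Bourguignon, Li
and Yau \cite{BLY94} proved that every K\"ahler form $\omega'$ on a compact
$m$-dimensional complex submanifold $Z\subset\CP^n$, not contained in a
hyperplane, satisfies
\begin{equation}\label{eq:BLY}
\lambda_1(Z,\omega')\leq 4m\,\frac{n+1}{n}\cdot
\frac{\int_Z\omega\wedge\omega'^{\,m-1}}{\int_Z\omega'^{\,m}} .
\end{equation}
For $\omega'=\omega$ the right-hand side is exactly the limit in
\eqref{eq:main}. This gives the following analogue of Friedman's theorem.

\begin{corollary}\label{cor:optimal}
Let $Z_k\subset\CP^n$ be the common zero set of $n-m$ independent standard
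Gaussian sections of $\mathcal O(k)$, where $1\leq m\leq n-1$. For every
$\eps>0$ we have, with overwhelming probability,
\[
4m\,\frac{n+1}{n}-k^{-1+\eps}\leq\lambda_1(Z_k)\leq4m\,\frac{n+1}{n}.
\]
The upper bound holds for every compact $m$-dimensional complex submanifold which
is not contained in a hyperplane.
\end{corollary}

Our second main result concerns isoperimetry and distances. Let $\ch(N)$ be the
Cheeger constant of $N$, that is, the infimum of
$\operatorname{area}(\partial\Omega)/\vol(\Omega)$ over smoothly bounded open
sets of at most half the total volume. Let $d_N$ be the Riemannian distance
of $N$.

\begin{theorem}\label{thm:metric}
Put $\gamma=1/(10n+10)$. With overwhelming probability,
\begin{equation}\label{eq:cheeger}
\ch(Z_k)\geq\frac mn\,\ch(M)-k^{-\gamma},
\end{equation}
and for all $x,y\in Z_k$,
\begin{equation}\label{eq:distance}
d_M(x,y)\leq d_{Z_k}(x,y)\leq\sqrt{\frac nm}\;d_M(x,y)+k^{-\gamma}.
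\end{equation}
\end{theorem}

By Cheeger's inequality $\ch^2\leq4\lambda_1$ and Theorem~\ref{thm:spectrum},
the constant $\ch(Z_k)$ is also bounded above. So \eqref{eq:cheeger} has the right
order of magnitude.

When $m=1$ and $k$ is large, the curve $Z_k$ also carries its conformal metric
of curvature $-1$. We denote the eigenvalues of that metric by
$\lambda_j^{\mathrm{hyp}}(Z_k)$.

\begin{theorem}\label{thm:hyperbolic}
Assume $m=1$. For every $j\geq1$ and $\eps>0$ we have, with overwhelming
probability,
\[
\Big|k\,\lambda_j^{\mathrm{hyp}}(Z_k)-\frac{\lambda_j(M)}{2n(n-1)}\Big|
\leq k^{-1/2+\eps}.
\]
\end{theorem}

\begin{example}
Let $Z_k\subset\CP^2$ be a random plane curve of degree $k$. Its eigenvalues
converge almost surely to the numbers $2l(l+2)$, $l\in\N_0$, taken with
multiplicity $(l+1)^3$. In particular $\lambda_1(Z_k)\to6$. We also have
$\limsup\diam Z_k\leq\pi/\sqrt2$. For the hyperbolic metric we get
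$\lambda_1^{\mathrm{hyp}}(Z_k)\sim3/k$. This is again optimal, since
\eqref{eq:BLY} gives $\lambda_1^{\mathrm{hyp}}\leq3/(k-3)$ for every smooth
plane curve of degree $k\geq4$.
\end{example}

We now state the CR form of Theorem~\ref{thm:spectrum}. The unit circle bundle
$X\subset L^*$ is a strictly pseudoconvex CR manifold. The space $H^0_{b,k}(X)$
of CR functions of weight $k$ for the circle action is identified with
$H^0(M,L^k)$. Let $Y_k\subset X$ be the common zero set of $r$ independent
standard Gaussian elements of $H^0_{b,k}(X)$. It is almost surely a strictly
pseudoconvex CR manifold of dimension $2m+1$. We lift $g$ to the Levi
distributions of $X$ and $Y_k$. Let $\lambda_j^b$ denote the eigenvalues of the
resulting sub-Laplacians, taken with respect to the contact volumes.

\begin{corollary}\label{cor:CR}
For every $j\in\N_0$ and $\eps>0$ we have
$|\lambda_j^b(Y_k)-\frac mn\lambda_j^b(X)|\leq k^{-1+\eps}$ with overwhelming
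probability.
\end{corollary}

\begin{remark}
The random functions of \cite{HHMS24} superpose all frequencies in a window
$(\delta_1k,\delta_2k)$. We do not treat that model, because
Lemma~\ref{lem:index} below uses a single frequency. We also do not identify the
limits of $\ch(Z_k)$ and $d_{Z_k}$.
\end{remark}

The proofs rest on two properties of $Z_k$. The first is that it is a minimal
submanifold. Hence the Laplacian of $\phi|_{Z_k}$ is, up to sign, the trace of the
Hessian of $\phi$ over $TZ_k$. Averaging over the tangent planes produces the
factor $m/n$, and no corrector appears. The same mechanism is familiar from
diffusions without drift in random media \cite{PV82}. It gives the upper bound
for the eigenvalues.

The main difficulty is to exclude functions of small energy which take different
values on neighbouring sheets. Here we use the second property, a local Lefschetz
theorem: every path in $M$ with endpoints on $Z_k$ can be pushed into $Z_k$ by
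moving its points by at most $k^{-1/2+\eps}$. We obtain it from Bott's
Morse-theoretic proof of the Lefschetz theorem \cite{Bott59}, by showing that no
gradient line of $|s_k|$ travels far. The zero set may have very thin necks, but
they are sparse and the paths can be made to avoid them. Minimality then controls
what happens near the necks. The rescaling and the quantitative transversality are
in the spirit of Donaldson \cite{Don96}.

The paper is organized as follows. Section~\ref{sec:prelim} collects facts on
Bergman kernels and complex submanifolds. The local Lefschetz theorem is proved in
Section~\ref{sec:Lefschetz}, and it yields a Poincar\'e inequality in
Section~\ref{sec:Poincare}. Section~\ref{sec:equi} treats the equidistribution of
tangent planes at small scales. Theorem~\ref{thm:spectrum},
Corollary~\ref{cor:CR} and Theorem~\ref{thm:hyperbolic} are proved in
Section~\ref{sec:spectrum}, and Theorem~\ref{thm:metric} in
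Section~\ref{sec:metric}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
We write $s=s_k$, $Z=Z_k$ and
\[
a:=m/n,\qquad b:=\log k,\qquad\hbar:=k^{-1/2}.
\]
The integer $k$ is always large. The letters $C,c$ denote positive constants
which depend neither on $k$, nor on $s$, nor on the points considered. An
intersection of $k^C$ events holds w.o.p.\ if each of them does, with uniform
bounds. A statement proved for every $\eps>0$ with a loss $k^{C\eps}$ also holds
with the loss $k^\eps$, and we use this without comment.

\emph{Until the end of Section~\ref{sec:concentration}, lengths, volumes and
norms refer to the rescaled metric $g_k:=kg$.} The manifolds $(M,g_k)$ and the
bundles $E_k$, with their Chern connections $\nabla$, have uniformly bounded
geometry. We write $B(x,t)$ for balls in $M$. Their volume is at most $Ct^{2n}$,
and at least $ct^{2n}$ if $t\leq\sqrt k$. We fix a maximal $1$-separated set
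$\{x_\alpha\}\subset M$. It has $O(k^n)$ points. We also take the $L^2$-product on
$H^0(M,E_k)$ with respect to $g_k$. This multiplies $s$ by a constant and does not
change $Z$.

For a section $Q$ of $\End(TM)$ and $x\in Z$, we put
$\tr_{TZ}Q=\sum_i\langle Qe_i,e_i\rangle$, where $e_1,\dots,e_{2m}$ is a real
orthonormal basis of $T_xZ$. Bilinear forms are identified with endomorphisms by
means of the metric.

\subsection{The Bergman kernel and the one-jet of a random section}
The covariance kernel $K(x,y)=\E[s(x)\otimes s(y)^*]$ is the Bergman kernel of
$E_k$. We use two known estimates, stated here for the metric $g_k$. The first is
the expansion on the diagonal \cite[Theorem 4.1.1]{MM07}:
\begin{equation}\label{eq:diag}
P(x):=K(x,x)=\pi^{-n}\Id_E+O(k^{-1})\quad\text{in }\cC^2(M,\End E).
\end{equation}
The second is the exponential estimate \cite[Theorem 1]{MM15}: for all
$p,q\in\N_0$,
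\begin{equation}\label{eq:decay}
|\nabla_x^p\nabla_y^qK(x,y)|\leq C_{p,q}\,e^{-c\,d(x,y)} .
\end{equation}
Since $s$ is holomorphic, $\nabla s(x)$ is complex linear. We consider the
one-jet
\[
\xi(x):=(s(x),\nabla s(x))\in E_{k,x}\oplus\Hom_\C(T_xM,E_{k,x}).
\]

\begin{lemma}\label{lem:jet}
\textup{(i)} The covariance of $\xi(x)$ is $\pi^{-n}\Id+O(k^{-1})$.

\textup{(ii)} For every $N\in\N$ there are $d_N,C_N\geq1$ with the following
property. If $y_1,\dots,y_N$ have mutual distances at least $d_N$, then the density
of $(\xi(y_1),\dots,\xi(y_N))$ at $(\xi_1,\dots,\xi_N)$ is at most
$C_N\prod_ie^{-c|\xi_i|^2}$.

\textup{(iii)} W.o.p.\ we have $|s|+|\nabla s|+|\nabla^2s|\leq b$ on $M$.
\end{lemma}

\begin{proof}
Let $R=kR^L+R^E$ be the curvature of $E_k$. For local holomorphic vector fields
$V,W$ we have $\nabla_{\ol W}s=0$ and $\nabla_{\ol W}\nabla_Vs=-R(V,\ol W)s$.
Hence
\[
\E[\nabla_Vs\otimes s^*]=\nabla_VP,\qquad
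\E[\nabla_Vs\otimes(\nabla_Ws)^*]=\nabla_{\ol W}\nabla_VP+R(V,\ol W)P .
\]
Now (i) follows from \eqref{eq:diag}, because $\frac i2kR^L$ is the K\"ahler
form of $g_k$ and $R^E$ has norm $O(k^{-1})$. By \eqref{eq:decay}, the off-diagonal
blocks of the joint covariance in (ii) are as small as we wish when $d_N$ is
large. This proves (ii).

By \eqref{eq:decay}, any fixed Sobolev norm of $s$ on $B(x_\alpha,2)$ has a
bounded second moment. It is the norm of a Gaussian vector in a Hilbert space, so
it exceeds $t$ with probability at most $Ce^{-ct^2}$. The Sobolev embedding and a
union bound give (iii).
\end{proof}

We will use the Kac--Rice formula \cite[Theorems 6.8 and 6.10]{AW09}. For $s$ it
reads
\begin{equation}\label{eq:KR}
\E\int_Z\Phi(x,\nabla s(x))\,d\!\vol_Z=
\int_M\int\Phi(x,B)\det(BB^*)\,p_x(0,B)\,dB\,d\!\vol_M ,
\end{equation}
where $p_x$ is the density of $\xi(x)$ and $\Phi$ is bounded and measurable.

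\subsection{Minimality and local volume}
A complex submanifold of a K\"ahler manifold has zero mean curvature. Thus, for
every Lipschitz function $u$ on $Z$ and every $\cC^1$ vector field $V$ on $M$,
\begin{equation}\label{eq:minimal}
\int_Zu\,\tr_{TZ}\nabla V\,d\!\vol_Z=-\int_Z\langle\nabla u,V\rangle\,d\!\vol_Z .
\end{equation}
We recall a standard consequence. Let $v(t)$ be the volume of the intrinsic ball of
radius $t\leq1$ about $x\in Z$. Taking $V=\frac12\nabla d(x,\cdot)^2$ in
\eqref{eq:minimal} gives $(2m-Ct^2)v(t)\leq tv'(t)$ for almost every $t$. Hence
\begin{equation}\label{eq:lowervol}
\vol\{y\in Z:d_Z(x,y)<t\}\geq c\,t^{2m},\qquad0<t\leq1 .
\end{equation}

For moments of nodal volumes of general Gaussian fields, see \cite{AGLS25} and the
references there. In the holomorphic case there is a short argument.

\begin{lemma}\label{lem:volume}
For every $N$ we have $\E[\vol(Z\cap B(x,4))^N]\leq C_N$, uniformly in $x$ and in
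large $k$. In particular, for every $\eps>0$, w.o.p.\
$\vol(Z\cap B(x,3))\leq k^\eps$ for all $x\in M$.
\end{lemma}

\begin{proof}
Choose holomorphic coordinates centred at $x$ in which $g_k$ tends to the Euclidean
metric on bounded sets. Let $v(t)$ now be the Euclidean volume of
$Z\cap\{|z|<t\}$. By Lelong's monotonicity theorem, $v(t)/t^{2m}$ is nondecreasing.
So for $t\geq5$,
\[
v(t+1)-v(t)\geq v(t)/t^{2m}\geq v(5)/5^{2m}.
\]
Fix $N$ shells $A_i=\{t_i\leq|z|<t_i+1\}$, with $t_i\geq5$, at mutual distances at
least $d_N$. Then
\[
\vol(Z\cap B(x,4))^N\leq C^N\prod_i\vol(Z\cap A_i).
\]
The product is the volume of the zero set of $(s(y_1),\dots,s(y_N))$ in
$A_1\times\dots\times A_N$. Its expectation is bounded, by the Kac--Rice formula
for this Gaussian field and Lemma~\ref{lem:jet}(ii). The last claim follows from
Markov's inequality at the points $x_\alpha$.
\end{proof}

\section{A Local Lefschetz Theorem}\label{sec:Lefschetz}

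The Lefschetz theorem implies that $Z$ is connected. In this section we prove that
it is connected at every scale above $k^\eps$, in the rescaled metric. We first
study the points where $|s|$ is almost critical or $Z$ is almost singular. Then we
follow the gradient flow of $|s|$.

\begin{theorem}\label{thm:Lefschetz}
Let $\eps>0$. With overwhelming probability the following holds. Every point of $M$
is within distance $k^\eps$ of $Z$. For every path $\beta\colon[0,1]\to M$ with
endpoints in $Z$, there is a path $\beta'\colon[0,1]\to Z$ with the same endpoints
such that $d(\beta(t),\beta'(t))\leq k^\eps$ for all $t$.
\end{theorem}

\subsection{Almost critical and almost singular points}

\begin{definition}
For a one-jet $\xi=(e,B)$ put
\[
\kappa(\xi):=\min_{|v|=1}\big(|e-\langle e,v\rangle v|+|B^*v|\big),\qquad
\sigma(\xi):=|e|+\min_{|v|=1}|B^*v| ,
\]
where $v$ runs over the unit vectors in the fibre of $E_k$. We write
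$\kappa(x)=\kappa(\xi(x))$ and $\sigma(x)=\sigma(\xi(x))$.
\end{definition}

On $Z$, the function $\sigma$ is the least singular value of $\nabla s$. Off $Z$
we have $d|s|=\operatorname{Re}\langle\nabla s,v\rangle$ with $v=s/|s|$. Therefore
\begin{equation}\label{eq:kappa}
\big|\nabla|s|\big|=|(\nabla s)^*v|\geq\kappa\quad\text{on }M\setminus Z .
\end{equation}
As functions of the jet, $\kappa$ and $\sigma$ are Lipschitz and unitarily
invariant. On the event in Lemma~\ref{lem:jet}(iii), they are thus $Cb$-Lipschitz
functions on $M$.

\begin{lemma}\label{lem:smallball}
For $0<t\leq1$ we have
\[
\int_{\kappa(\xi)\leq t,\ |\xi|\leq b}e^{-c|\xi|^2}d\xi\leq b^Ct^{2n},\qquad
\int_{\sigma(\xi)\leq t,\ |\xi|\leq b}e^{-c|\xi|^2}d\xi\leq b^Ct^{2n+2}.
\]
\end{lemma}

\begin{proof}
Choose a $(t/b)$-dense subset of $\CP^{r-1}$ with at most $C(b/t)^{2r-2}$ points.
If $\kappa(\xi)\leq t$ and $|\xi|\leq b$, then for one of these points $[v]$ the jet
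$\xi$ lies within $Ct$ of the subspace $\{e\in\C v,\ B^*v=0\}$. This subspace has
complex codimension $r-1+n$, so the integral over its $Ct$-neighbourhood is at most
$Ct^{2(r-1+n)}$. Summing over $[v]$ gives the first bound. For the second one, use
the subspaces $\{e=0,\ B^*v=0\}$, of codimension $r+n$.
\end{proof}

\begin{lemma}\label{lem:sparse}
Let $\eps>0$, $\delta=k^{-\eps}$, $\rho=k^\eps$ and $\eta=\rho^{-2n}$. The
following statements hold w.o.p.
\begin{itemize}
\item[(i)] On every $\cC^1$ arc whose endpoints are at distance at least $b$, the
part where $\kappa\geq\delta$ has length at least $1/2$.
\item[(ii)] For every $x\in M$, the set $\{\sigma\leq\eta\}\cap B(x,10\rho)$ is
covered by at most $b$ balls of radius $b$.
\item[(iii)] $\sigma\geq\exp(-b^{3/2})$ on $M$.
\end{itemize}
\end{lemma}

\begin{proof}
We work on the event in Lemma~\ref{lem:jet}(iii), and we fix $N\in\N$.

(i) Suppose that an arc violates the claim. Let $x_\alpha$ be within distance $1$ of
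its initial point. Put
\[
t_i=i(d_N+3),\qquad A_i=\{t_i\leq d(x_\alpha,\cdot)\leq t_i+3\},
\qquad1\leq i\leq N .
\]
For large $k$ the arc crosses all these shells. The function $d(x_\alpha,\cdot)$ is
$1$-Lipschitz. So the values in $[t_i+1,t_i+2]$ which it takes at points of the arc
with $\kappa<\delta$ form a set of measure at least $1/2$. Hence $A_i$ contains
$c/\delta$ disjoint balls of radius $\delta$ on which $\kappa\leq Cb\delta$.
Therefore
\[
V_i:=\vol\{y\in A_i:\kappa(y)\leq Cb\delta,\ |\xi(y)|\leq b\}\geq
c\,\delta^{2n-1},\qquad1\leq i\leq N .
\]
On the other hand, Lemmas~\ref{lem:jet}(ii) and \ref{lem:smallball} give
$\E\prod_iV_i\leq C_N(b^C\delta^{2n})^N$. By Markov's inequality and a union bound
over $\alpha$, such an arc exists with probability at most $C_Nk^n(b^C\delta)^N$.
Since $N$ is arbitrary, (i) follows.

(ii) Suppose that $\{\sigma\leq\eta\}\cap B(x_\alpha,11\rho)$ contains $N$ points at
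mutual distances at least $d_N+2$. Consider the $d_N$-separated $N$-tuples of points
of $B(x_\alpha,12\rho)$ at which $\sigma\leq Cb\eta$ and $|\xi|\leq b$. They form a
set of volume at least $(c\eta^{2n})^N$. The expected volume of this set is at most
$C_N(\rho^{2n}b^C\eta^{2n+2})^N$. So this happens for some $\alpha$ with probability
at most $C_Nk^n(b^C\rho^{-2n})^N$. If it does not happen, each set in (ii) is covered
by fewer than $N$ balls of radius $d_N+2$. Both numbers are less than $b$ for
large $k$.

(iii) Put $t=\exp(-b^{3/2})$. If $\sigma(y)<t$, then $\sigma\leq Cbt$ on $B(y,t)$.
By the same argument with $N=1$, such a point exists with probability at most
$k^nb^Ct^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Lefschetz}}
The next lemma is the index estimate of Bott \cite{Bott59}, in the form for vector
bundles due to Griffiths \cite{Gr69}.

\begin{lemma}\label{lem:index}
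At every critical point of $|s|^2$ in $M\setminus Z$, the Hessian has at least
$m+1\geq2$ negative eigenvalues.
\end{lemma}

\begin{proof}
At such a point the image of $\nabla s$ is orthogonal to $s\neq0$. So
$T:=\ker\nabla s$ has complex dimension at least $n-r+1=m+1$. For a vector $W$ of
type $(1,0)$,
\[
\partial\ol\partial|s|^2(W,\ol W)=|\nabla_Ws|^2-\langle R(W,\ol W)s,s\rangle ,
\]
and $R(W,\ol W)$ is positive definite when $W\neq0$ and $k$ is large. Let $J$ be
the complex structure. It follows that the Hessian $H$ satisfies
$H(V,V)+H(JV,JV)<0$ for all $V\in T\setminus\{0\}$. If $H\geq0$ on a real subspace
$T'\subset T$, then $T'\cap JT'=\{0\}$, so $\dim_\R T'\leq\dim_\C T$. Thus $H|_T$
has at least $\dim_\C T$ negative eigenvalues.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:Lefschetz}}]
We work on the events of Lemma~\ref{lem:jet}(iii) and Lemma~\ref{lem:sparse}, with
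$\delta=k^{-\eps/2}$. Since $\nabla s$ is surjective along $Z$, formula
\eqref{eq:kappa} shows that the critical set of $|s|$ in $M\setminus Z$ is compact.
We perturb $|s|$ slightly in $\cC^2$, on a compact subset of $M\setminus Z$, to a
function $G$ which is positive and Morse on $M\setminus Z$. If the perturbation is
small enough, then
\[
G\leq2b,\qquad|\nabla G|\geq\kappa-\delta/2\quad\text{on }M\setminus Z ,
\]
and by Lemma~\ref{lem:index} the finitely many critical points of $G$ have index at
least $2$.

The function $G^2$ is smooth on $M$. Let $\Psi_t$ be the flow of $-\nabla G^2$. It
fixes $Z$ pointwise. Along a trajectory in $M\setminus Z$, the function $G$ decreases
at the rate $|\nabla G|$ per unit length. By Lemma~\ref{lem:sparse}(i), it drops by
at least $\delta/4$ on each subarc whose endpoints are at distance at least $b$. A
trajectory therefore has at most $8b/\delta$ such subarcs with disjoint interiors.
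Hence
\begin{equation}\label{eq:travel}
d(y,\Psi_t(y))\leq b(8b/\delta+1)\leq k^\eps-2\qquad
\text{for all }y\in M,\ t\geq0 .
\end{equation}

Let $\Sigma$ be the union of the stable manifolds of the critical points of $G$ in
$M\setminus Z$. These have codimension at least $2$, and they stay away from $Z$. If
$y\notin\Sigma$, then $G(\Psi_t(y))$ decreases to $0$. Since $M\setminus\Sigma$ is
dense, the first claim follows from \eqref{eq:travel}.

Now let $\beta$ be a path with endpoints in $Z$. By transversality we can make it
avoid $\Sigma$, keeping its endpoints and moving its points by at most $1$. Then
$G\circ\Psi_t\circ\beta\to0$ uniformly, by Dini's theorem. So for large $t$ the path
$\Psi_t\circ\beta$ lies in a tubular neighbourhood of $Z$ of radius less than $1$.
Its projection to $Z$ is the required path $\beta'$.
\end{proof}

\section{A Poincar\'e Inequality on the Zero Set}\label{sec:Poincare}

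We now turn Theorem~\ref{thm:Lefschetz} into an inequality for functions. It holds
around every point of $M$, including the points where $Z$ is nearly singular.

\begin{theorem}\label{thm:Poincare}
There is $C_0=C_0(n)$ with the following property. Let $0<\eps<1/5$ and
$\rho=k^\eps$. With overwhelming probability, for all $x\in M$, all Lipschitz
functions $u$ on $Z$ and $p\in\{1,2,\infty\}$,
\[
\inf_{u_0\in\C}\|u-u_0\|_{L^p(Z\cap B(x,\rho))}\leq
\rho^{C_0}\|\nabla u\|_{L^p(Z\cap B(x,5\rho))} .
\]
\end{theorem}

\begin{proof}
Put $\ell=\rho^{1/2}$, $\eta=\rho^{-2n}$ and $S=\{\sigma\leq\eta\}$. We work on the
events of Lemmas~\ref{lem:jet}(iii), \ref{lem:volume} and \ref{lem:sparse}, and on
that of Theorem~\ref{thm:Lefschetz} with $\ell$ in place of $k^\eps$. We use normal
coordinates at $x$. On $B(x,20\rho)$ the metric is Euclidean up to $O(\rho^2/k)$,
and the Christoffel symbols are $O(\rho/k)$. In particular, Euclidean and Riemannian
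distances differ by $o(1)$. Write $I=\|\nabla u\|_{L^p(Z\cap B(x,5\rho))}$.

\emph{Step 1: the case $p=\infty$.}
By Theorem~\ref{thm:Lefschetz}, any two points of $Z\cap B(x,\rho)$ are joined by a
path in $Z\cap B(x,2\rho)$. Take a maximal subset of this path which is $1$-separated
for $d_Z$. By \eqref{eq:lowervol} and Lemma~\ref{lem:volume}, it has at most
$C\rho^{2n+1}$ points. Joining those at intrinsic distance at most $2$ gives a
connected graph. So the two given points are joined in $Z\cap B(x,3\rho)$ by a path of
length at most $C\rho^{2n+1}$. This proves the claim for $p=\infty$. From now on
$p\in\{1,2\}$.

\emph{Step 2: removing the necks.}
Take the centres of the balls in Lemma~\ref{lem:sparse}(ii), and consider the closed
Euclidean balls of radius $2\ell$ about them. Whenever two balls meet, replace them by
one ball which contains both and whose radius is the sum of their radii. We end with
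disjoint closed Euclidean balls $B_i$, with centres $y_i$ and radii $R_i$, such that
$\sum_iR_i\leq2b\ell\leq\rho/10$. Let $B_i'$ be the concentric open ball of radius
$R_i-1$. Every point of $B(x,5\rho)\setminus\bigcup_iB_i'$ is at distance more than
$\ell+1$ from $S$. Put
\[
Y=(Z\cap B(x,2\rho))\setminus\bigcup_iB_i',\qquad
Y'=(Z\cap B(x,3\rho))\setminus S .
\]
Then \emph{any two points of $Y$ are joined by a path in $Y'$.} Indeed, take the
segment between them and replace its intersection with each $B_i'$ by an arc on
$\partial B_i'$. The resulting path lies in $B(x,5\rho/2)\setminus\bigcup_iB_i'$.
Theorem~\ref{thm:Lefschetz} moves it into $Z$ by at most $\ell$, hence into $Y'$.

\emph{Step 3: the inequality on $Y$.}
At $y\in Y'$ the least singular value of $\nabla s$ exceeds $\eta$, and the second
derivatives of $s$ are bounded by $b$. Put $\tau=c\eta/b$ with $c$ small. By the
implicit function theorem, in $B(y,20\tau)$ the set $Z$ is a graph over $T_yZ$ of slope
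at most $1/10$. Let $W_y$ be the part of this graph over the ball of radius $5\tau$.
It contains $Z\cap B(y,4\tau)$ and is $2$-bi-Lipschitz to a Euclidean ball. If $u_y$
is the mean of $u$ over $W_y$, the Euclidean Poincar\'e inequality gives
\[
\|u-u_y\|_{L^p(W_y)}\leq C\tau I .
\]
Let $\mathcal N$ be a maximal $\tau$-separated subset of $Y'$. Then
$\#\mathcal N\leq C(\rho/\tau)^{2n}$. Call $y,y'\in\mathcal N$ adjacent if
$d(y,y')\leq3\tau$. In that case $W_y\cap W_{y'}$ contains $Z\cap B(y,\tau)$, which
has volume at least $c\tau^{2m}$. Thus $|u_y-u_{y'}|\leq C\tau^{1-2m/p}I$. By Step~2,
all points of $\mathcal N$ within distance $\tau$ of $Y$ lie in one component of the
adjacency graph. The corresponding sets $W_y$ cover $Y$. Since
$\tau^{-1}\leq\rho^{2n+1}$, we obtain a constant $u_0$ with
\begin{equation}\label{eq:onY}
\|u-u_0\|_{L^p(Y)}\leq\rho^{C_1}I,\qquad C_1=C_1(n).
\end{equation}

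\emph{Step 4: filling in the necks.}
Suppose that $B_i$ meets $B(x,\rho)$. Then $B_i\subset B(x,2\rho)$ and
$Z\cap(B_i\setminus B_i')\subset Y$. Choose a cut-off function $0\leq\chi\leq1$
supported in $B_i$, with $\chi=1$ on $B_i'$ and $|\nabla\chi|\leq C$. The Euclidean
position field $V(y)=y-y_i$ satisfies $|V|\leq\rho$ and
$\tr_{TZ}\nabla V=2m+o(1)\geq1$ on $B_i$. Applying \eqref{eq:minimal} to the function
$\chi|u-u_0|^p$, we get
\[
\int_Z\chi|u-u_0|^p\leq p\rho\int_Z\chi|u-u_0|^{p-1}|\nabla u|
+C\rho\int_{Y\cap B_i}|u-u_0|^p .
\]
For $p=2$ we apply Young's inequality to the first term on the right and absorb. In
both cases,
\[
\int_{Z\cap B_i'}|u-u_0|^p\leq C\rho^p\int_{Z\cap B_i}|\nabla u|^p
+C\rho\int_{Y\cap B_i}|u-u_0|^p .
\]
Summing over these disjoint balls and using \eqref{eq:onY} completes the proof.
\end{proof}

\section{Equidistribution of Tangent Planes}\label{sec:equi}

We need an equidistribution estimate which holds for all test tensors at once,
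including those that oscillate at the scale $\hbar$. Let $dV$ be the volume form of
$(M,g)$. Put $v_0=n!/(m!\,\pi^r)$ and
\[
\nu:=\frac{\vol_{Z,g}}{v_0k^r}=k^{-n}\,\frac{\vol_{Z,g_k}}{v_0},\qquad
\cD(Q):=\int_Z\tr_{TZ}Q\,d\nu-a\int_M\tr Q\,dV ,
\]
where $Q$ is a section of $\End(TM)$. The mass $\nu(Z)$ is bounded, since the volume
of $Z$ is determined by the top Chern class of $E_k$. For a function $U$ on $M$ we
have
\begin{equation}\label{eq:scalar}
\cD\Big(\frac U{2m}\Id\Big)=\int_ZU\,d\nu-\int_MU\,dV .
\end{equation}
The estimates below extend to complex $Q$ by linearity.

\subsection{Concentration for a single test tensor}\label{sec:concentration}
In the next proof we obtain independence by truncating a white noise. This device is
common in the percolation theory of Gaussian fields, see for example \cite{MV20}.

\begin{lemma}\label{lem:concentration}
Let $Q$ be a deterministic $\cC^1$ section of $\End(TM)$, which may depend on $k$. Put
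$q_\alpha=\sup_{B(x_\alpha,2)}(|Q|+|\nabla Q|)$. For every $\eps>0$ we have w.o.p.
\[
k^n|\cD(Q)|\leq k^\eps\Big(\sum_\alpha q_\alpha^2\Big)^{1/2}
+Ck^{-1}\sum_\alpha q_\alpha .
\]
The bounds on the exceptional probability do not depend on $Q$.
\end{lemma}

\begin{proof}
We first compute the expectation. Let $B$ be a standard complex Gaussian $r\times n$
matrix. Then $\E\det(BB^*)=n!/m!$. By unitary invariance, the mean of the orthogonal
projection onto $\ker B$, weighted by $\det(BB^*)$, is $a\Id$. By
Lemma~\ref{lem:jet}(i), the density $p_x$ in \eqref{eq:KR} differs from the Gaussian
density with covariance $\pi^{-n}\Id$ by at most $Ck^{-1}e^{-c|\xi|^2}$. The scalar
factor $\pi^{-n}$ cancels in \eqref{eq:KR}. Hence
\begin{equation}\label{eq:mean}
k^n|\E\,\cD(Q)|\leq Ck^{-1}\sum_\alpha q_\alpha .
\end{equation}

Let $\{\chi_\alpha\}$ be a partition of unity subordinate to the balls
$B(x_\alpha,2)$, with bounded gradients. We omit the indices with $q_\alpha=0$. For a
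holomorphic section $s'$ put
\[
X_\alpha(s')=q_\alpha^{-1}\int_{Z'}\chi_\alpha\tr_{TZ'}Q\,d\!\vol_{Z'},\qquad
Z'=\{s'=0\},
\]
if $s'$ vanishes transversally on the closure of $B(x_\alpha,2)$. Put $X_\alpha(s')=0$
otherwise. By Lemma~\ref{lem:volume}, $\E X_\alpha(s)^2\leq C$, and
$|X_\alpha(s)|\leq k^\eps$ w.o.p.

We realize $s$ as $s(x)=\int_MK(x,y)\,dW(y)$, where $W$ is a complex Gaussian white
noise on $L^2(M,E_k)$. Define the Gaussian holomorphic sections
\[
s^\alpha(x)=\int_{B(x_\alpha,b^2)}K(x,y)\,dW(y).
\]
By \eqref{eq:decay}, any fixed Sobolev norm of $s-s^\alpha$ on $B(x_\alpha,5)$ has
second moment $O(e^{-cb^2})$. So w.o.p., with a smaller $c$,
\[
\|s-s^\alpha\|_{\cC^2(B(x_\alpha,4))}\leq e^{-cb^2}\qquad\text{for all }\alpha .
\]
For $0\leq t\leq1$ put $s^{(t)}=s+t(s^\alpha-s)$ and $B_t=\nabla s^{(t)}$. By
Lemma~\ref{lem:sparse}(iii), near the zero set of $s^{(t)}$ in $B(x_\alpha,4)$ the least
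singular value of $B_t$ is at least $\frac12\exp(-b^{3/2})$. There the vector field
\[
-B_t^*(B_tB_t^*)^{-1}(s^\alpha-s)
\]
has $\cC^1$-norm at most $\exp(Cb^{3/2}-cb^2)$, which is smaller than any power of
$k^{-1}$. Its flow carries the zero set of $s$ to that of $s^\alpha$. Together with
Lemma~\ref{lem:volume}, this gives $|X_\alpha(s)-X_\alpha(s^\alpha)|\leq k^{-1}$ for
all $\alpha$, w.o.p.

Let $\widetilde X_\alpha$ be the truncation of $X_\alpha(s^\alpha)$ to
$[-k^\eps,k^\eps]$. Then $|X_\alpha(s)-\widetilde X_\alpha|\leq k^{-1}$ w.o.p. By the
Cauchy--Schwarz inequality on the exceptional event, we also have
$|\E X_\alpha(s)-\E\widetilde X_\alpha|\leq Ck^{-1}$. Split the indices into
$O(b^{4n})$ classes, in each of which the balls $B(x_\alpha,b^2)$ are disjoint. Within
a class the variables $\widetilde X_\alpha$ are independent. By Hoeffding's inequality,
the sum of $q_\alpha(\widetilde X_\alpha-\E\widetilde X_\alpha)$ over a class has
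modulus at most $k^{2\eps}(\sum q_\alpha^2)^{1/2}$, except with probability
$2\exp(-k^{2\eps}/2)$. Since
\[
k^n\big(\cD(Q)-\E\,\cD(Q)\big)
=v_0^{-1}\sum_\alpha q_\alpha\big(X_\alpha(s)-\E X_\alpha(s)\big),
\]
the lemma follows from these estimates and \eqref{eq:mean}.
\end{proof}

\subsection{An estimate for all test tensors}
\emph{From now on we use the original metric $g$, unless we say otherwise.} Norms
$\|\cdot\|_p$ refer to $dV$ on $M$ and to $\nu$ on $Z$. For a tensor $Q$ on $M$, let
$Q^\sharp(x)$ be the essential supremum of $|Q|$ on the ball of radius $\hbar$
about $x$.

\begin{theorem}\label{thm:equi}
Let $\eps>0$.
\begin{itemize}
\item[(i)] If $Q$ is smooth and independent of $k$, then $|\cD(Q)|\leq k^\eps\hbar^2$
w.o.p.
\item[(ii)] W.o.p., all Lipschitz sections $Q$ of $\End(TM)$ satisfy
\[
|\cD(Q)|\leq k^\eps\hbar\int_M\big(Q^\sharp+(\nabla Q)^\sharp\big)\,dV .
\]
\end{itemize}
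\end{theorem}

\begin{proof}
In (i) the numbers $q_\alpha$ are bounded. So Lemma~\ref{lem:concentration} gives
$|\cD(Q)|\leq C(k^{\eps-n/2}+k^{-1})$, which suffices because $n\geq2$.

For (ii) we use a partition of unity and local frames which do not depend on $k$. We may
thus assume that $Q=UQ_0$. Here $Q_0$ is one of finitely many fixed smooth tensors, $U$
is a Lipschitz function, and both are compactly supported in a fixed bounded chart. In
this chart,
\[
U(x)=\int\Gamma(x-y)\cdot\nabla U(y)\,dy,\qquad\Gamma(x)=c_n\frac{x}{|x|^{2n}} .
\]
With a smooth cut-off at the scale $\hbar$, write $\Gamma=\Gamma_0+\Gamma_1$. Here
$\Gamma_0$ is supported in $\{|x|\leq c\hbar\}$, the kernel $\Gamma_1$ vanishes on
$\{|x|\leq c\hbar/2\}$, and $c$ is small.

We have $|\Gamma_0*\nabla U|(x)\leq C\hbar\,(\nabla U)^\sharp(y)$ whenever
$d(x,y)\leq\hbar/2$. By Lemma~\ref{lem:volume}, balls of radius $\hbar$ have
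$\nu$-measure at most $Ck^\eps\hbar^{2n}$. Averaging over $y$ and integrating over $x$,
we obtain
\[
|\cD((\Gamma_0*\nabla U)Q_0)|\leq Ck^\eps\hbar\int_M(\nabla U)^\sharp\,dV .
\]

Next fix $y$, and apply Lemma~\ref{lem:concentration} to the components of
$\Gamma_1(\cdot-y)Q_0$. For these tensors
\[
q_\alpha\leq C\hbar^{1-2n}\big(1+d(x_\alpha,y)/\hbar\big)^{1-2n}.
\]
Since $4n-2>2n$, we get $(\sum q_\alpha^2)^{1/2}\leq C\hbar^{1-2n}$. Also
$\sum q_\alpha\leq C\hbar^{-2n}$. So w.o.p.
\[
|\cD(\Gamma_1(\cdot-y)Q_0)|\leq Ck^\eps\hbar .
\]
The left-hand side is $k^C$-Lipschitz in $y$. A union bound over a net of polynomial
size shows that w.o.p.\ the estimate holds for all $y$ in the chart. Integrating it
against $|\nabla U(y)|\,dy$ proves (ii).
\end{proof}

\section{The Spectrum of the Zero Set}\label{sec:spectrum}

In this section we first combine Theorems~\ref{thm:Poincare} and \ref{thm:equi} to
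transfer functions from $Z$ to $M$. We then prove Theorem~\ref{thm:spectrum},
Corollary~\ref{cor:CR} and Theorem~\ref{thm:hyperbolic}.

\subsection{Transfer of functions to the ambient manifold}

\begin{proposition}\label{prop:transfer}
Let $\eps>0$. With overwhelming probability there is a linear map $u\mapsto U$, from
Lipschitz functions on $Z$ to $\cC^\infty(M)$, which preserves real functions and has
the following properties. For $p\in\{1,2,\infty\}$,
\begin{equation}\label{eq:T1}
\|u-U|_Z\|_p\leq k^\eps\hbar\|\nabla u\|_p,\qquad
\|U^\sharp\|_p\leq k^\eps\|u\|_p,\qquad
\|(\nabla U)^\sharp\|_p\leq k^\eps\|\nabla u\|_p .
\end{equation}
For all $\cC^1$ sections $Q$ of $\End(TM)$,
\begin{equation}\label{eq:T2}
\Big|\int_Zu\tr_{TZ}Q\,d\nu-a\int_MU\tr Q\,dV\Big|
\leq k^\eps\hbar\,\|Q\|_{\cC^1}\big(\|u\|_1+\|\nabla u\|_1\big).
\end{equation}
Finally,
\begin{equation}\label{eq:T3}
\big|\,\|u\|_2^2-\|U\|_2^2\,\big|\leq k^\eps\hbar\,\|u\|_{H^1}^2 .
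\end{equation}
\end{proposition}

\begin{proof}
For \eqref{eq:T1} we use the metric $g_k$ once more. Let $\rho=k^\eps$ with $\eps$
small, and let $\{y_i\}$ be a maximal $(\rho/8)$-separated subset of $M$. Choose a
smooth partition of unity $\{\chi_i\}$ subordinate to the balls $B(y_i,\rho/4)$, with
bounded gradients. By Theorem~\ref{thm:Lefschetz} and \eqref{eq:lowervol}, w.o.p.\
$\vol(Z\cap B(x,\rho/2))\geq c$ for all $x\in M$. Let $u_i$ be the mean of $u$ over
$Z\cap B(y_i,\rho)$, and put
\[
U=\sum_iu_i\chi_i .
\]
Theorem~\ref{thm:Poincare} gives
\[
\|u-u_i\|_{L^p(Z\cap B(y_i,\rho))}\leq2\rho^{C_0}
\|\nabla u\|_{L^p(Z\cap B(y_i,5\rho))} .
\]
The balls $B(y_i,5\rho)$ have bounded overlap, and $u-U=\sum_i\chi_i(u-u_i)$ on $Z$.
Hence $\|u-U\|_{L^p(Z)}\leq C\rho^{C_0}\|\nabla u\|_{L^p(Z)}$.

If the supports of $\chi_i$ and $\chi_{i'}$ meet $B(x,1)$, then both $B(y_i,\rho)$ and
$B(y_{i'},\rho)$ contain $B(x,\rho/2)$. Comparing $u_i$ and $u_{i'}$ with $u$ on this
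ball bounds $|u_i-u_{i'}|$. Since $\sum_i\nabla\chi_i=0$, we obtain
\[
\sup_{B(x,1)}|\nabla U|\leq C\rho^{C_0}\|\nabla u\|_{L^p(Z\cap B(x,6\rho))},\qquad
\sup_{B(x,1)}|U|\leq C\|u\|_{L^p(Z\cap B(x,2\rho))} .
\]
Taking $L^p$-norms in $x$ and returning to $g$ gives \eqref{eq:T1}.

In \eqref{eq:T2}, replace $u$ by $U|_Z$ using \eqref{eq:T1}, and apply
Theorem~\ref{thm:equi}(ii) to $UQ$. For \eqref{eq:T3}, do the same with
$|U|^2\Id/2m$, using \eqref{eq:scalar}.
\end{proof}

\begin{remark}\label{rmk:bundle}
Let $F$ be a Hermitian bundle with a unitary connection. Embed it isometrically in a
trivial bundle. For a section $u$ of $F|_Z$, apply the map above to each component of
$u$ and project the result to $F$. The covariant derivative of a section differs from
its componentwise derivative by a bounded term of order zero. So we obtain a section $U$
of $F$ which satisfies \eqref{eq:T1} for $p=2$, with $\|u\|_{H^1}$ in place of
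$\|\nabla u\|_2$. It also satisfies \eqref{eq:T3}, and \eqref{eq:T2} holds for
$F$-valued $Q$, with products replaced by Hermitian products.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:spectrum}}
We treat the Bochner Laplacians $\Delta_M$ and $\Delta_Z$ of a bundle $F$. Let
$\phi_0,\phi_1,\dots$ be an orthonormal basis of eigensections of $\Delta_M$, with
eigenvalues $\mu_0\leq\mu_1\leq\dots$. Let $\lambda_0\leq\lambda_1\leq\dots$ be the
eigenvalues of $\Delta_Z$. We write $(\cdot,\cdot)_M$ and $(\cdot,\cdot)_Z$ for the
$L^2$-products. We fix $j$ and a small $\eps>0$. All statements below hold w.o.p.

\emph{Step 1: the upper bound.}
We apply Theorem~\ref{thm:equi}(i) to the tensors
$\langle\phi_i,\phi_l\rangle\Id/2m$ and
$\langle\nabla_\bullet\phi_i,\nabla_\bullet\phi_l\rangle$. For $i,l$ in any fixed
finite range, this gives
\begin{equation}\label{eq:gram}
(\phi_i,\phi_l)_Z=\delta_{il}+O(k^\eps\hbar^2),\qquad
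(\Delta_Z\phi_i,\phi_l)_Z=a\mu_i\delta_{il}+O(k^\eps\hbar^2).
\end{equation}
By the min-max principle, $\lambda_j\leq a\mu_j+O(k^\eps\hbar^2)$.

\emph{Step 2: restricted eigensections are weak quasimodes.}
Since $Z$ is minimal, $\Delta_Z(\phi|_Z)=-\tr_{TZ}\nabla^2\phi$. Put
\[
Q_i=\nabla^2\phi_i+\frac{\mu_i}{2n}\,\phi_i\Id .
\]
Then $\tr Q_i=0$ on $M$, and $\tr_{TZ}Q_i=-(\Delta_Z-a\mu_i)\phi_i$ on $Z$. By elliptic
estimates, $\|\phi_i\|_{\cC^3}\leq C(1+\mu_i)^{n+2}$. We apply \eqref{eq:T2} to $Q_i$
and to $\phi_i\Id/2m$. For all $i$ and $u$ we obtain
\begin{equation}\label{eq:residual}
\big|(u,(\Delta_Z-a\mu_i)\phi_i)_Z\big|+\big|(u,\phi_i)_Z-(U,\phi_i)_M\big|
\leq Ck^\eps\hbar(1+\mu_i)^{n+2}\|u\|_{H^1}.
\end{equation}

\emph{Step 3: there are no additional eigenvalues.}
Fix $\delta>0$ and suppose that $\lambda_j\leq a\mu_j-\delta$. Let $u$ be a normalized
eigensection of $\Delta_Z$ with eigenvalue $\lambda\leq\lambda_j$. Then
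$\|u\|_{H^1}\leq C$. For $i\geq j$ we have $|\lambda-a\mu_i|\geq\delta$, so
\eqref{eq:residual} gives
\[
|(U,\phi_i)_M|\leq C_\delta k^\eps\hbar(1+\mu_i)^{n+2}.
\]
For $\Lambda\geq1$ there are at most $C\Lambda^n$ indices with $\mu_i\leq\Lambda$. For
the remaining indices we use
$\sum_i\mu_i|(U,\phi_i)_M|^2=\|\nabla U\|_2^2\leq Ck^{2\eps}$. Hence
\[
\sum_{i\geq j}|(U,\phi_i)_M|^2\leq
C_\delta k^{2\eps}\big(k^{-1}\Lambda^{3n+4}+\Lambda^{-1}\big).
\]
Choose $\Lambda=k^{1/(3n+5)}$. For small $\eps$ the right-hand side tends to zero.

Now apply this to orthonormal eigensections for $\lambda_0,\dots,\lambda_j$. By
\eqref{eq:T3} and polarization, their transfers to $M$ are orthonormal up to $o(1)$.
These $j+1$ sections lie within $o(1)$ of the $j$-dimensional span of
$\phi_0,\dots,\phi_{j-1}$. This is impossible for large $k$. Together with Step~1, we
have shown that $|\lambda_j-a\mu_j|<\delta$ w.o.p., for every fixed $j$ and $\delta$.

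\emph{Step 4: the rate.}
Put $\mu=\mu_j$, and let $\mathcal V$ be the $\mu$-eigenspace of $\Delta_M$. Fix
$\delta>0$ smaller than half the distance from $a\mu$ to the other values $a\mu_i$. Let
$\Pi$ be the spectral projection of $\Delta_Z$ for the interval
$(a\mu-\delta,a\mu+\delta)$. By Step~3, its rank is $\dim\mathcal V$, and the interval
contains $\lambda_j$.

For a unit vector $\phi\in\mathcal V$, write $\phi|_Z=\Pi\phi+w$. By
\eqref{eq:residual}, $(\Delta_Z-a\mu)\phi$ has norm $O(k^\eps\hbar)$ in the dual of
$H^1$. For $\lambda\geq0$ outside the interval we have
$|\lambda-a\mu|\geq c(1+\lambda)$. Expanding in eigensections of $\Delta_Z$, we deduce
that
\begin{equation}\label{eq:w}
\|w\|_{H^1}\leq Ck^\eps\hbar .
\end{equation}
Consider the quadratic form $q(u)=((\Delta_Z-a\mu)u,u)_Z$. By \eqref{eq:gram} and
\eqref{eq:w},
\[
q(\Pi\phi)=q(\phi)-q(w)=O(k^{2\eps}\hbar^2),\qquad\|\Pi\phi\|_2=1+o(1).
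\]
In particular $\Pi$ is injective on $\mathcal V$, so it maps $\mathcal V$ onto the range
of $\Pi$. Thus every eigenvalue in the interval equals $a\mu+O(k^{2\eps-1})$. Every
corresponding eigensection is a multiple of some $\Pi\phi$, so \eqref{eq:w} also gives
the statement on eigenfunctions. \qed

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:CR}}]
The manifold $Y_k$ is the restriction of the circle bundle to $Z_k$, where $E$ is
trivial of rank $r$. Decompose functions into Fourier modes along the fibres. On the
mode $l\in\Z$, the sub-Laplacians of $X$ and $Y_k$ act as the Bochner Laplacians of
$L^l$ and $L^l|_{Z_k}$. By the Bochner--Kodaira formula, these are bounded below by
$2n|l|$ and $2m|l|$ respectively. So only finitely many $l$, independently of $k$,
contribute eigenvalues of $X$ below $\lambda_j^b(X)+1$ or eigenvalues of $Y_k$ below
$a(\lambda_j^b(X)+1)$. For each such $l$, apply Theorem~\ref{thm:spectrum} with $F=L^l$
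to all eigenvalues up to and including the first one which exceeds $\lambda_j^b(X)+1$.
The claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hyperbolic}}
Here $m=1$ and $r=n-1$. All integrals are taken over $Z$ with respect to the induced
area. Let $\mathcal K$ be the Gauss curvature of $Z$, and put
$D=\det(\nabla s\,(\nabla s)^*)$ on $Z$. The map $\bigwedge^r\nabla s$ is a holomorphic
isomorphism from the determinant of the normal bundle onto $\det E_k$, and its squared
norm is $D$. The adjunction formula therefore gives
\[
\mathcal K=-\theta+\tfrac12\Delta\log D,\qquad
\theta\,\omega|_Z=2\pi\big(c_1(E_k)-c_1(TM)\big)\big|_Z ,
\]
where $c_1$ denotes the Chern form. Thus $\theta=2rk+O(1)>0$.

Let $e^{2f}g|_Z$ be the hyperbolic metric, so that $\Delta f+\mathcal K=-e^{2f}$. The
function $w=f+\frac12\log D$ satisfies
\[
\Delta w=\theta-e^{2f}=\theta-e^{2w}/D .
\]
By the maximum principle, $\min(\theta D)\leq e^{2w}\leq\max(\theta D)$.
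Lemmas~\ref{lem:jet}(iii) and \ref{lem:sparse}(iii) then give $|w|\leq b^2$ w.o.p.

For a real smooth function $u$ on $Z$, define $A_0,A_1,A_2,I\geq0$ by
\[
A_0^2=\int|\nabla u|^2,\quad A_1^2=\int u^2\theta,\quad
A_2^2=\int u^2e^{2f},\quad I^2=\int u^2|\nabla w|^2 .
\]
Testing the equation for $w$ against $u^2w$ gives
$I^2\leq b^2(A_1^2+A_2^2)+2b^2A_0I$. Hence $I\leq Cb^2(A_0+A_1+A_2)$. Testing it against
$u^2$ gives
\[
|A_1^2-A_2^2|\leq2A_0I\leq Cb^2A_0(A_0+A_1+A_2).
\]
Distinguishing the cases $A_1+A_2\leq A_0$ and $A_1+A_2>A_0$, we conclude that
$|A_1-A_2|\leq Cb^2A_0$.

The Dirichlet integral $A_0^2$ is conformally invariant. So for $j\geq1$ the min-max
principle reads
\[
\lambda_j^{\mathrm{hyp}}(Z)^{-1/2}=\sup_{\dim\mathcal W=j+1}\
\inf_{u\in\mathcal W\setminus\{0\}}\frac{A_2}{A_0}.
\]
The same expression with $A_1$ in place of $A_2$ equals
$((2rk+O(1))/\lambda_j(Z))^{1/2}$. The two expressions differ by at most $Cb^2$. By
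Theorem~\ref{thm:spectrum}, $\lambda_j(Z)=\lambda_j(M)/n+O(k^{-1+\eps})$, and the
theorem follows. \qed

\section{Isoperimetry and Distances}\label{sec:metric}

Proposition~\ref{prop:transfer} bounds $\nabla U$ only up to a factor $k^\eps$. In this
section we use minimality to remove that factor after a slight smoothing, and we deduce
Theorem~\ref{thm:metric}. Put
\[
t=k^{-1/(4n+4)},\qquad U_t=e^{-t\Delta}U .
\]
We take $\eps$ so small that the error terms $k^{C\eps}\sqrt t$ and $k^{C\eps-1/4}$ below
are $o(k^{-\gamma})$. We work on the events of Theorems~\ref{thm:Lefschetz} and
\ref{thm:equi}(ii) and of Proposition~\ref{prop:transfer}. All functions are real. By a
standard heat kernel estimate,
\begin{equation}\label{eq:smoothing}
\|U-U_t\|_p\leq C\sqrt t\,\|\nabla U\|_p\leq Ck^\eps\sqrt t\,\|\nabla u\|_p,
\qquad p\in\{1,\infty\}.
\end{equation}

\subsection{A gradient comparison}

\begin{lemma}\label{lem:gradient}
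Let $u$ be Lipschitz on $Z$, and put $e(u)=Ck^{\eps-1/4}(\|u\|_1+\|\nabla u\|_1)$ with
$C$ large. Then
\begin{align*}
a\|\nabla U_t\|_1&\leq e^{Ct}\|\nabla u\|_1+e(u),\\
a\|\nabla U_t\|_\infty&\leq\big(e^{Ct}\sqrt a+Ck^{\eps-1/4}\big)\|\nabla u\|_\infty+e(u).
\end{align*}
\end{lemma}

\begin{proof}
Let $V$ be a smooth vector field on $M$, and let $V_t$ be its image under the heat
semigroup of the Hodge Laplacian on one-forms. This semigroup commutes with the
divergence. By the Bochner formula, $|V_t|\leq e^{Ct}e^{-t\Delta}|V|$. Moreover,
\[
\|V_t\|_{\cC^2}\leq Ct^{-n-1}\|V\|_1=Ck^{1/4}\|V\|_1 .
\]
We apply \eqref{eq:T2} to $Q=\nabla V_t$ and then use \eqref{eq:minimal}. This gives
\begin{equation}\label{eq:duality}
a\int_M\langle\nabla U_t,V\rangle\,dV=-a\int_MU\tr\nabla V_t\,dV
\leq\int_Z\langle\nabla u,V_t\rangle\,d\nu+e(u)\|V\|_1 .
\end{equation}
The first claim follows by taking the supremum over $|V|\leq1$.

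For the second claim, let $V_t^\top$ be the projection of $V_t$ to $TZ$. Consider the
tensor
\[
Q=\frac12\Big(\frac{\sqrt a\,|V_t|}{2m}\Id+\frac{V_t\otimes V_t}{\sqrt a\,|V_t|}\Big),
\]
extended by $0$ where $V_t=0$. Its Lipschitz norm is at most $C\|V_t\|_{\cC^1}$. The
inequality of arithmetic and geometric means gives $|V_t^\top|\leq\tr_{TZ}Q$. Also
$a\tr Q=\sqrt a\,|V_t|$. By Theorem~\ref{thm:equi}(ii),
\[
\int_Z|V_t^\top|\,d\nu\leq\big(e^{Ct}\sqrt a+Ck^{\eps-1/4}\big)\|V\|_1 .
\]
Insert this into \eqref{eq:duality} and take the supremum over $\|V\|_1\leq1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:metric}}
By the coarea formula, the Cheeger constant is the infimum of
$\|\nabla u\|_1/\min_{u_0\in\R}\|u-u_0\|_1$ over nonconstant Lipschitz functions $u$. So
let $u$ be Lipschitz on $Z$, normalized by
\[
\|u\|_1=\min_{u_0\in\R}\|u-u_0\|_1=1 .
\]
We must bound $\|\nabla u\|_1$ from below, and we may assume that
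$\|\nabla u\|_1\leq\ch(M)$. Let $u_0$ be a median of $U_t$ on $M$. Then
$|u_0|\leq C\|U\|_1\leq Ck^\eps$. We use successively \eqref{eq:smoothing},
Theorem~\ref{thm:equi}(ii) for the tensor $|U-u_0|\Id/2m$, and \eqref{eq:T1}. This gives
\[
\|U_t-u_0\|_1=\|u-u_0\|_1+o(k^{-\gamma})\geq1-o(k^{-\gamma}).
\]
Hence, by Lemma~\ref{lem:gradient},
\[
a\,\ch(M)\big(1-o(k^{-\gamma})\big)\leq a\|\nabla U_t\|_1
\leq\|\nabla u\|_1+o(k^{-\gamma}).
\]
The error terms are uniform in $u$, so \eqref{eq:cheeger} follows.

The first inequality in \eqref{eq:distance} is clear. For the second one, recall that
$Z$ is connected by Theorem~\ref{thm:Lefschetz}. Fix $x\in Z$ and put $u=d_Z(x,\cdot)$.
Then $|\nabla u|\leq1$ and $u(x)=0$. By \eqref{eq:T1}, the function $U$ is
$k^\eps$-Lipschitz on $M$, and $|u-U|\leq k^\eps\hbar$ on $Z$. Thus
$\|u\|_\infty\leq Ck^\eps$, and Lemma~\ref{lem:gradient} gives
\[
\|\nabla U_t\|_\infty\leq a^{-1/2}+o(k^{-\gamma}).
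\]
By \eqref{eq:smoothing}, $u=U_t+o(k^{-\gamma})$ uniformly on $Z$. Therefore, uniformly in
$x,y\in Z$,
\[
d_Z(x,y)=U_t(y)-U_t(x)+o(k^{-\gamma})\leq\sqrt{\frac nm}\;d_M(x,y)+o(k^{-\gamma}).
\]
This proves \eqref{eq:distance}. \qed

\end{document}
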